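\documentclass[12pt]{article}
\usepackage[a4paper, total={6.2in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cut}{\mathsf{Cut}}

\title{Strict inequalities for critical exponents\\ in three-dimensional percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the susceptibility and volume exponents of Bernoulli bond percolation on $\Z^3$ differ from their mean-field values: $\gamma>1$ and $\delta>2$. We do not assume that the exponents exist. What we prove are polynomial improvements, valid at every scale, of the mean-field bounds of Aizenman--Newman and Aizenman--Barsky, and of the correlation inequalities behind them. The main step holds in every dimension $d\ge2$. It improves Hammersley's lower bound on the critical two-point function by a power, and corresponds to the strict inequality $\eta<1$. No box-crossing estimate is used.
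\end{abstract}

\section*{Introduction}

We study Bernoulli bond percolation on $\Z^d$, $d\ge 2$, in which edges are open independently with probability $p$. Let $p_c$ be the critical parameter, $K_x$ the cluster of $x$, $K=K_0$, and $\Lambda_n=[-n,n]^d\cap\Z^d$. The two-point function, the susceptibility and the correlation length are defined by
\[
\tau_p(x)=\p_p[0\leftrightarrow x],\qquad \chi(p)=\E_p|K|,\qquad \frac1{\xi(p)}=-\lim_{n\to\infty}\frac1n\log\tau_p(ne_1).
\]
It is expected that, as $p\uparrow p_c$, $n\to\infty$ and $|x|\to\infty$,
\begin{align*}
\chi(p)&=(p_c-p)^{-\gamma+o(1)},& \p_{p_c}[|K|\ge n]&=n^{-1/\delta+o(1)},\\
\xi(p)&=(p_c-p)^{-\nu+o(1)},& \tau_{p_c}(x)&=|x|^{-(d-2+\eta)+o(1)}.
\end{align*}
Aizenman and Newman \cite{AN84} and Aizenman and Barsky \cite{AB87} proved the mean-field bounds $\gamma\ge1$ and $\delta\ge2$. Both are equalities for $d\ge11$ \cite{HS90,BA91,FH17}, and Kesten and Zhang \cite{KZ87} showed that both are strict in the plane. They are conjectured to be strict for every $d<6$. Our first result proves this in dimension three.

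\begin{theorem}\label{thm:exponents}
Let $d=3$. There exists $c>0$ such that, for all $p<p_c$ and all $n\ge1$,
\[
\chi(p)\ge c\,(p_c-p)^{-1-c}\qquad\text{and}\qquad \E_{p_c}\big[|K|\wedge n\big]\ge c\,n^{1/2+c}.
\]
In particular, $\gamma>1$ and $\delta>2$ whenever these exponents exist.
\end{theorem}

\begin{remark}
Hyperscaling inequalities show that the exponents cannot \emph{all} take their mean-field values when $d<6$; see Chayes and Chayes \cite{CC87} and Tasaki \cite{Tas87}. They leave open the possibility that $\gamma=1$ and $\delta=2$, with only the exponents involving Euclidean distance being anomalous. For example, when $d=3$, the values $(\gamma,\delta,\nu,\eta)=(1,2,1,1)$ satisfy Hutchcroft's inequality $(2-\eta)(\delta+1)\le d(\delta-1)$ \cite{Hut21}. To our knowledge, neither $\gamma>1$ nor $\delta>2$ was known for nearest-neighbour percolation on $\Z^d$ with $d\ge3$. Simulations give $\gamma\approx1.79$ and $\delta\approx5.29$ for $d=3$ \cite{WZZGD13}.
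\end{remark}

The mean-field bounds come from two inequalities of van den Berg--Kesten (BK) type,
\[
\E_p\big[|K_0|\,|K_{e_1}|\,\1_{0\not\leftrightarrow e_1}\big]\le\chi(p)^2\qquad\text{and}\qquad \E_p|K|^2\le\chi(p)^3 .
\]
The first compares two arms with the square of one arm, each arm being weighted by its volume. The second is the tree-graph inequality of \cite{AN84}. Theorem~\ref{thm:exponents} follows from the next result, which says that both lose a power.

\begin{theorem}\label{thm:BK}
Let $d=3$. There exist $c>0$ and $C<\infty$ such that, for all $p<p_c$,
\[
\E_p\big[|K_0|\,|K_{e_1}|\,\1_{0\not\leftrightarrow e_1}\big]\le C\chi(p)^{2-c}\qquad\text{and}\qquad \E_p|K|^2\le C\chi(p)^{3-c}.
\]
\end{theorem}

\begin{remark}
Our starting point is the work of Radhakrishnan and Tassion \cite{RT24}, who proved that the planar two-arm exponent is strictly larger than twice the one-arm exponent. They show that a correlation inequality loses a constant factor at each scale, using Russo--Seymour--Welsh theory and arm separation. We also collect a constant factor per scale, but we have to do so without these tools.
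\end{remark}

The core of the paper holds in all dimensions. An argument of Hammersley \cite{Ham57} shows that $\sum_{x\in\Lambda_n}\tau_{p_c}(x)\gtrsim n$, that is, $\eta\le1$. We improve this by a power.

\begin{theorem}\label{thm:eta}
Let $d\ge2$. There exists $c=c(d)>0$ such that, for all $p<p_c$ and all $n\ge1$,
\[
\chi(p)\ge c\,\xi(p)^{1+c},\qquad \sum_{x\in\Lambda_n}\tau_{p_c}(x)\ge c\,n^{1+c},\qquad \p_{p_c}[0\leftrightarrow\partial\Lambda_n]\ge c\,n^{-\frac{d-1}2+c}.
\]
\end{theorem}

\begin{remark}
For $d=3$, the last bound says that the one-arm exponent is strictly smaller than $1$. This improves the upper bound $d/3$ of Dewan and Muirhead \cite{DM23}. For the Ising model, Duminil-Copin and Panis \cite{DP25} obtained $\eta\le1/2$ in dimension three by a reflection argument for random currents, a tool that is not available here. We do not use the recently announced absence of percolation at $p_c$ on $\Z^3$ \cite{OAI26}, since the whole argument takes place at $p<p_c$.
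\end{remark}

\begin{remark}
The constant $c$ is effective but extremely small. We do not obtain Theorem~\ref{thm:exponents} for $d=4,5$. Our deduction would require $\chi\gtrsim\xi^{d/3+c}$, and Theorem~\ref{thm:eta} provides this only for $d\le3$.
\end{remark}

Let us describe the proof of Theorem~\ref{thm:eta}. Explore $K$ one vertex at a time. If $K$ crosses a slab of width $r$ on its way to a vertex $y$, then at least $r$ vertices of the slab are joined to $y$ through unexplored territory at the moment they are found. Counting these vertices gives Hammersley's bound. We give the vertices of $K$ weights, of average at most one, such that these vertices have total weight $r^{1+c}$. The gain comes from branches that join the crossing from behind. Either such a branch offers a second route, which increases the number of vertices that we count, or it is found late by the exploration, and part of its weight can be passed on to other vertices.

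It remains to show that such branches exist at a positive fraction of scales. This is done in Section~\ref{sec:threads}, using only the Harris-FKG inequality and the fact that $\Z^{d-1}$ is ordered. The passage from one scale to all scales, by a union bound over straight runs and a measure spread along the crossing, is modelled on the work of Aizenman and Burchard \cite{AB99}. Their hypothesis is an upper bound on crossing probabilities, and Proposition~\ref{prop:thread} below takes its place.

\section{A branching estimate}\label{sec:threads}

In this section we show that a crossing of many consecutive slabs has a uniformly positive probability to die out or to branch. The estimate holds at every scale and from every starting set. Throughout the section, $p<p_c$. In particular $p\le1/2$ and all clusters are finite.

\subsection{Notation}

A \emph{slab} is a set of the form $\{x\in\Z^d: a\le x_1<a'\}$. A \emph{cell} of a slab $S$ is the vertex set of a connected component of the open subgraph induced on $S$. The \emph{transverse coordinate} of $x$ is $(x_2,\dots,x_d)$, and $\Z^{d-1}$ acts on $\Z^d$ by translating it. We order $\Z^{d-1}$ lexicographically. This order is invariant under translations.

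We use the mass-transport principle on $\Z^{d-1}$ (see \cite[Chapter 8]{LP16}): for an invariant random rule of sending mass, the expected mass sent by $0$ equals the expected mass it receives. Here is a consequence. Consider an invariant random partition of a random subset of $\Z^{d-1}$ into finite classes. Let $U$ be the class of $0$, with $U=\emptyset$ if $0$ is not in the subset. For every non-negative random function $f$ that is invariant jointly with the partition,
\begin{equation}\label{eq:reroot}
\E\big[f(0)\1_{U\ne\emptyset}\big]=\E\Big[\frac{\1_{U\neq\emptyset}}{|U|}\sum_{u\in U}f(u)\Big].
\end{equation}

\subsection{Threads}

Let $S_0,S_1,S_2,\dots$ be consecutive slabs, listed from left to right or from right to left. Fix $V>0$, and call a cell \emph{heavy} if it has at least $V$ vertices. Let $A_0$ be a cell of $S_0$. A \emph{thread of length $\ell$ from $A_0$} is a sequence $A_1,\dots,A_\ell$, where $A_i$ is a heavy cell of $S_i$, such that for every $1\le i\le\ell$:
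\begin{itemize}
\item[(T1)] $A_{i-1}$ is joined to $A_i$ by an open path in $S_{i-1}\cup S_i$;
\item[(T2)] every open path in $S_0\cup\dots\cup S_i$ from $A_0$ to a heavy cell of $S_i$ meets $A_i$.
\end{itemize}
By (T2), $A_i$ is the first heavy cell of $S_i$ met by any such path. Hence there is at most one thread of a given length from $A_0$. Set
\[
\eps=10^{-5}.
\]
We call the thread \emph{narrow} if the open component of $A_1$ in $S_1\cup\dots\cup S_\ell$ has at most $e^{\eps\ell}|A_1|$ vertices.

\begin{proposition}\label{prop:thread}
There exists an absolute constant $\ell_0$ such that the following holds for all $\ell\ge\ell_0$, all $p<p_c$, all slabs $S_0,\dots,S_\ell$ and all $V>0$. Given any configuration inside $S_0$ and any cell $A_0$ of this configuration, the conditional probability that there is a narrow thread of length $\ell$ from $A_0$ is at most $1-\eps$.
\end{proposition}

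\subsection{Proof of Proposition~\ref{prop:thread}}

Fix the configuration inside $S_0$ and the cell $A_0$, and write $\p$ for the law of the remaining edges. Suppose, for a contradiction, that a narrow thread of length $\ell$ exists with probability larger than $1-\eps$. We start a thread from every translate of $A_0$, and show that these threads must coalesce at an exponential rate.

For $u\in\Z^{d-1}$, translate the configuration inside $S_0$ by $u$, leaving all other edges unchanged. Let $\Omega_i$ be the set of $u$ for which the resulting configuration has a thread of length $i$ from $A_0+u$, and denote its cells by $A_1(u),\dots,A_i(u)$. The construction is invariant in law under transverse translations. We have $\Omega_1\supset\dots\supset\Omega_\ell$ and $\p[0\notin\Omega_\ell]<\eps$.

Threads that meet stay together: for $1\le i<\ell$ and $u,w\in\Omega_{i+1}$,
\begin{equation}\label{eq:nest}
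A_i(u)=A_i(w)\quad\Longrightarrow\quad A_{i+1}(u)=A_{i+1}(w).
\end{equation}
Indeed, take an open path in $S_i\cup S_{i+1}$ from $A_i(u)$ to $A_{i+1}(u)$. By (T2), the first heavy cell of $S_{i+1}$ that it meets equals both $A_{i+1}(u)$ and $A_{i+1}(w)$.

For $u\in\Omega_i$, let
\[
U_i(u)=\{w\in\Omega_i: A_i(w)=A_i(u)\}.
\]
Set $U_i(u)=\emptyset$ for $u\notin\Omega_i$, and write $U_i=U_i(0)$. These classes are almost surely finite. To see this, let each $u\in\Omega_i$ send unit mass to the smallest transverse coordinate of a vertex of $A_i(u)$, and note that the expected mass received is at most one.

\paragraph{Step 1: classes are rarely singletons.} We claim that, for $1\le i\le\ell$,
\begin{equation}\label{eq:two}
\p[|U_i|\ge2]\ge1-3\eps.
\end{equation}
Since $p\le1/2$, the cell $A_0$ has at least two vertices adjacent to $S_1$. Let $a\ne a'$ be the transverse coordinates of two of them. Suppose that $U_i(w)=\{w\}$. By (T1), there is an open edge between $S_0$ and $A_1(w)$. Let $z$ be the smallest transverse coordinate of such an edge. For $u\in\{z-a,z-a'\}$, this edge joins $A_0+u$ to $A_1(w)$. So if $u\in\Omega_i$, then $A_1(u)=A_1(w)$ by (T2), and $u=w$ by \eqref{eq:nest}. Thus at least one of $z-a$ and $z-a'$ lies outside $\Omega_i$, and we let $w$ send unit mass to each one that does.

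Only points outside $\Omega_i$ receive mass, and each receives at most $2$. Indeed, the receiver determines $z$ up to two choices, $z$ determines the cell $A_1(w)$, and this cell determines $w$ because $w$ is alone in its class. Therefore $\p[|U_i|=1]\le2\eps$, which gives \eqref{eq:two}.

\paragraph{Step 2: the next cell is almost determined by its own slab.} Fix $1\le i<\ell$. Consider a second configuration that agrees with the first one inside $S_0$ and inside $S_{i+1}$, and in which all other edges are resampled independently. We denote the associated objects with a prime. Note that $U_i$ and $U_i'$ are independent and have the same law. Let
\[
\Gamma=\{u\in\Omega_\ell\cap\Omega'_{i+1}: A_{i+1}(u)=A'_{i+1}(u)\}.
\]
We claim that
\begin{equation}\label{eq:Gamma}
\p[0\notin\Gamma]\le7\eps.
\end{equation}

Condition on the configuration inside $S_{i+1}$, which determines its heavy cells. For a set $\mathcal A$ of such cells, let $H_{\mathcal A}$ be the event that some open path in $S_0\cup\dots\cup S_{i+1}$ joins $A_0$ to a cell of $\mathcal A$ without meeting any other heavy cell of $S_{i+1}$. This event is increasing in the remaining edges.

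Let $\pi(G)$ be the conditional probability that $0\in\Omega_{i+1}$ and $A_{i+1}(0)=G$, and let $q=1-\sum_G\pi(G)$. When $0\in\Omega_{i+1}$, the event $H_{\mathcal A}$ occurs if and only if $A_{i+1}(0)\in\mathcal A$. In particular, $H_{\mathcal A}\cap H_{\mathcal A^c}$ has conditional probability at most $q$, and the Harris-FKG inequality gives
\[
\sum_{G\in\mathcal A}\pi(G)\sum_{G'\notin\mathcal A}\pi(G')\le q.
\]
Average this over a random set $\mathcal A$ containing each heavy cell independently with probability $1/2$. We obtain $\sum_{G\ne G'}\pi(G)\pi(G')\le4q$, and hence
\[
\sum_G\pi(G)^2\ge(1-q)^2-4q\ge1-6q.
\]
The left-hand side is the conditional probability that $A_{i+1}(0)$ and $A'_{i+1}(0)$ both exist and are equal. Since $\E q\le\eps$ and $\p[0\notin\Omega_\ell]\le\eps$, this proves \eqref{eq:Gamma}.

\paragraph{Step 3: classes grow.} Set $W_i(u)=U_i(u)\cap\Omega_\ell$ and $W_i=W_i(0)$. By \eqref{eq:nest}, we have $W_1\subset\dots\subset W_\ell$ on the event $0\in\Omega_\ell$. We claim that, for $1\le i<\ell$,
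\begin{equation}\label{eq:grow}
\p\big[0\in\Omega_\ell,\ |W_{i+1}|\ge\tfrac65|W_i|\big]\ge\tfrac1{40}.
\end{equation}
Applying \eqref{eq:nest} in both configurations, we see that
\begin{equation}\label{eq:union}
W_{i+1}\supset(U_i\cup U_i')\cap\Gamma\qquad\text{on the event }0\in\Gamma.
\end{equation}
So we need to show that $U_i$ and $U_i'$ are often substantially different.

By \eqref{eq:reroot}, conditionally on $|U_i|=k\ge1$, the number $R$ of positive elements of $U_i$ is uniform on $\{0,\dots,k-1\}$. If $k\ge2$, then
\[
\p\big[R+\tfrac12\ge\tfrac23k\ \big|\ |U_i|=k\big]=\tfrac1k\big\lfloor\tfrac k3+\tfrac12\big\rfloor\ge\tfrac14 .
\]
The same holds for the number $R'$ of negative elements of $U_i'$. Since $|U_i\cup U_i'|\ge R+R'+1$, independence and \eqref{eq:two} show that, with probability at least $\frac1{32}(1-3\eps)^2$,
\begin{equation}\label{eq:spread}
|U_i'|\ge|U_i|\ge2\qquad\text{and}\qquad|U_i\cup U_i'|\ge\tfrac23\big(|U_i|+|U_i'|\big).
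\end{equation}
Moreover, \eqref{eq:reroot}, \eqref{eq:Gamma} and Markov's inequality give $\p[|U_i\setminus\Gamma|>|U_i|/15]\le105\eps$, and likewise for $U_i'$. If \eqref{eq:spread} holds, $0\in\Gamma$, and neither of these two exceptional events occurs, then \eqref{eq:union} yields
\[
|W_{i+1}|\ge\big(\tfrac23-\tfrac1{15}\big)\big(|U_i|+|U_i'|\big)\ge\tfrac65|W_i|.
\]
This proves \eqref{eq:grow}, because $\frac1{32}(1-3\eps)^2-217\eps\ge\frac1{40}$.

\paragraph{Step 4: conclusion.} By \eqref{eq:grow}, with probability at least $1/80$ the event in \eqref{eq:grow} occurs for at least $(\ell-1)/80$ values of $i$. In that case
\begin{equation}\label{eq:exp}
0\in\Omega_\ell\qquad\text{and}\qquad|W_\ell|\ge(6/5)^{(\ell-1)/80}|W_1|.
\end{equation}
For $u\in\Omega_\ell$, let $C(u)$ be the open component of $A_1(u)$ in $S_1\cup\dots\cup S_\ell$, and set
\[
f(u)=\frac{|A_1(u)|}{|C(u)|}\cdot\frac{|W_\ell(u)|}{|W_1(u)|}.
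\]
By (T1), $C(u)$ contains $A_\ell(u)$, so it is the same for all $u\in W_\ell$. The average of $f$ over $W_\ell$ is therefore the total size of the distinct cells $A_1(u)$, $u\in W_\ell$, divided by $|C(0)|$. This is at most one. By \eqref{eq:reroot} and Markov's inequality, $\p[0\in\Omega_\ell,\ f(0)\ge160]\le1/160$. Together with \eqref{eq:exp}, this shows that, with probability at least $1/160$, there is a thread from $A_0$ and it satisfies
\[
|C(0)|\ge\tfrac1{160}(6/5)^{(\ell-1)/80}|A_1|.
\]
Since $\frac1{80}\log\frac65>\eps$, such a thread is not narrow once $\ell$ is larger than an absolute constant. As $1/160>\eps$, we have reached a contradiction. \qed

\section{Strict inequalities for critical exponents}

\subsection{Notation and background}

We write $f\lesssim g$ or $g\gtrsim f$ when $f\le Cg$ for a constant $C$ depending only on $d$. We often omit $p$ from the notation.

\paragraph{The subcritical phase.} The following facts can be found in \cite[Chapters 6 and 10]{Gri99}. On $(0,p_c)$, the functions $\xi$ and $\chi$ are continuous and increasing, with ranges $(0,\infty)$ and $(1,\infty)$ respectively. The volume $|K|$ has an exponential tail, locally uniformly in $p<p_c$. Finally,
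\begin{equation}\label{eq:decay}
\tau_p(x)\le e^{-\|x\|_\infty/\xi(p)}\qquad\text{for all }x\in\Z^d.
\end{equation}
In particular, when $\xi=\xi(p)$ is large enough,
\begin{equation}\label{eq:tail}
\sum_{\|x\|_\infty>\xi\log^2\xi}\tau_p(x)\le\sum_{\|x\|_\infty>\xi\log^2\xi}\sqrt{\tau_p(x)}\le1.
\end{equation}

\paragraph{Sums over hyperplanes.} Let $g(k)=\sum_{x:\,x_1=k}\tau_p(x)$. The BK inequality gives $g(k+k')\le g(k)g(k')$ for $k,k'\ge1$. Hence $g(k)^n\ge\tau_p(nke_1)$, and letting $n\to\infty$ we obtain
\begin{equation}\label{eq:plane}
g(k)\ge e^{-k/\xi(p)}\qquad\text{for all }k\ge1.
\end{equation}

\paragraph{The three-point function.} Gladkov \cite[Theorem 1.1]{Gla24} proved that, for all $x,y\in\Z^d$,
\begin{equation}\label{eq:gladkov}
\p_p[0\leftrightarrow x,\ 0\leftrightarrow y]^2\le8\,\tau_p(x)\tau_p(y)\tau_p(y-x).
\end{equation}
We use this only to deduce Theorem~\ref{thm:BK} from Theorem~\ref{thm:eta}.

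\subsection{The two-point function}

We first derive Theorem~\ref{thm:eta} from the next lemma, whose proof occupies Sections~\ref{sec:thin} to~\ref{sec:main}.

\begin{lemma}\label{lem:main}
There exist an integer $b\ge2$ and $c>0$, depending only on $d$, such that the following holds. If $r$ is a sufficiently large power of $b$ and $r\le\xi(p)\le br$, then
\[
\sum_{x:\,x_1\ge r}\tau_p(x)\gtrsim r^{1+c}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:eta}]
It suffices to treat large values of $\xi(p)$ and $n$. The first bound follows from Lemma~\ref{lem:main}, applied to the largest power of $b$ not exceeding $\xi(p)$.

Now let $r$ be a large power of $b$, and choose $p<p_c$ with $\xi(p)=r$. By Lemma~\ref{lem:main}, \eqref{eq:tail} and monotonicity in $p$,
\begin{equation}\label{eq:far}
\sum_{x:\ x_1\ge r,\ \|x\|_\infty\le r\log^2r}\tau_{p_c}(x)\gtrsim r^{1+c}.
\end{equation}
For the second bound, take the largest $r$ with $r\log^2r\le n$. For the third, take the smallest $r>2n$. Then independence in disjoint boxes shows that each term of \eqref{eq:far} is at most $\p_{p_c}[0\leftrightarrow\partial\Lambda_n]^2$, and the number of terms is $\lesssim n^d\log^{2d}n$. In both cases, the logarithms are absorbed by decreasing $c$.
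\end{proof}

\subsection{Susceptibility and volume in dimension three}

In this section $d=3$. The deductions below are in the spirit of the known inequalities between exponents \cite{DN85,New86,Hut21}.

\begin{proof}[Proof of Theorem~\ref{thm:BK}]
We may assume that $p$ is close to $p_c$, since otherwise both left-hand sides are bounded. Summing the square root of \eqref{eq:gladkov} over $x$ and $y$, and using Cauchy--Schwarz twice together with \eqref{eq:tail}, we get
\[
\E|K|^2\le\sqrt8\sum_x\sqrt{\tau(x)}\sum_y\sqrt{\tau(y)\tau(y-x)}\le\sqrt8\,\chi\sum_x\sqrt{\tau(x)}\lesssim\chi^{3/2}\big(\xi\log^2\xi\big)^{3/2}.
\]
By Theorem~\ref{thm:eta}, there exists $a\in(0,1)$ such that
\begin{equation}\label{eq:second}
\E_p|K|^2\lesssim\chi(p)^{3-a}\qquad\text{for all }p<p_c.
\end{equation}
This is the second inequality of the theorem.

For the first, let $n_1$ and $n_0$ be the numbers of open and closed edges with an endpoint in $K$, and set $Z=n_1/p-n_0/(1-p)$. The open cluster of the origin equals a given subgraph with probability $p^{n_1}(1-p)^{n_0}$. Differentiating term by term, which the exponential tail of $|K|$ allows, gives $\chi'(p)=\E[|K|Z]$. Differentiating the identity $\sum p^{n_1}(1-p)^{n_0}=1$ twice gives
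\[
\E Z^2=\E\Big[\frac{n_1}{p^2}+\frac{n_0}{(1-p)^2}\Big]\lesssim\chi .
\]
By Cauchy--Schwarz and \eqref{eq:second},
\begin{equation}\label{eq:ode}
\chi'(p)\lesssim\chi(p)^{2-a/2}\qquad\text{for }p_c/2\le p<p_c.
\end{equation}
To conclude, use Russo's formula in the form given in \cite{AN84}, namely
\[
\chi'(p)=\frac{2d}{1-p}\,\E_p\big[|K_0|\,|K_{e_1}|\,\1_{0\not\leftrightarrow e_1}\big].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Integrating \eqref{eq:ode} from $p$ to $p_c$, where $\chi$ diverges, gives $\chi(p)^{-(1-a/2)}\lesssim p_c-p$. This is the first bound.

For the second, let $\mu_n=\E_{p_c}[|K|\wedge n]$ and choose $p<p_c$ with $\chi(p)=2\mu_n$. Since $\E_p[|K|\1_{|K|\le n}]\le\mu_n$, Cauchy--Schwarz and \eqref{eq:second} give
\[
\mu_n^2\le\E_p\big[|K|\1_{|K|>n}\big]^2\lesssim\mu_n^{3-a}\,\p_{p_c}[|K|>n]=\mu_n^{3-a}(\mu_{n+1}-\mu_n).
\]
Thus $\mu_{n+1}^{2-a}-\mu_n^{2-a}\ge\mu_n^{1-a}(\mu_{n+1}-\mu_n)\gtrsim1$. Summing over $n$ yields $\mu_n\gtrsim n^{1/(2-a)}$.
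\end{proof}

\subsection{Thin levels}\label{sec:thin}

We return to general $d\ge2$ and fix the constants. For an integer $m$, set
\[
\ell=m^2,\qquad b=10m^3,\qquad M=30d\log b,\qquad\lambda=e^{-bM}.
\]
We choose $m$ large enough, depending only on $d$, that $\ell\ge\ell_0$ and
\begin{equation}\label{eq:constants}
\frac{M}{\eps m}\le\frac1{10},\qquad 2\sqrt{2(1-\eps)^m}\le b^{-10d}.
\end{equation}
From now on, $r=b^J$ with $J$ large, and $p<p_c$ satisfies $r\le\xi(p)\le br$.

For $0\le j\le J$, the \emph{slabs of level $j$} are the sets $\{x:kb^j\le x_1<(k+1)b^j\}$, $k\in\Z$. Their cells are the \emph{cells of level $j$}, and $D_j(v)$ denotes the one containing the vertex $v$.

Let $1\le j\le J$. We say that $v$ is \emph{thin at level $j$} if the following holds in at least one of the two directions, with the threshold $V=\lambda|D_{j-1}(v)|$ for heavy cells.
\begin{itemize}
\item The $m\ell$ slabs of level $j-1$ that follow the one containing $v$ all lie in the slab of level $j$ containing $v$.
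\item These slabs contain $m$ successive narrow threads of length $\ell$. The first starts from $D_{j-1}(v)$, and each of the others starts from the last cell of the preceding one.
\end{itemize}
Let $\mathcal G$ be the event that $K\subset\Lambda_{r^2}$ and that no vertex of $\Lambda_{r^2}$ is thin at $J/2$ or more of the levels $1,\dots,J$.

\begin{lemma}\label{lem:good}
If $J$ is large enough, then $\E[|K|\1_{\mathcal G^c}]\le1$.
\end{lemma}

\begin{proof}
Fix $v$, and let $\mathcal F_j$ be generated by the edges inside the slab of level $j$ containing $v$. These $\sigma$-algebras increase with $j$, and thinness at level $j$ is $\mathcal F_j$-measurable. The threshold $V$ at level $j$ is $\mathcal F_{j-1}$-measurable. Revealing the slabs in order and applying Proposition~\ref{prop:thread} $m$ times, we get
\[
\p[v\text{ is thin at level }j\mid\mathcal F_{j-1}]\le2(1-\eps)^m .
\]
By a union bound over sets of levels and \eqref{eq:constants}, $v$ is thin at $J/2$ or more levels with probability at most $2^J(2(1-\eps)^m)^{J/2}\le r^{-10d}$.

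Let $t=\sum_{x\notin\Lambda_{r^2}}\tau(x)$. By \eqref{eq:decay}, $t$ decays faster than any power of $r$. Since $|\Lambda_{r^2}|\le r^{3d}$,
\[
\E[|K|\1_{\mathcal G^c}]\le r^{3d}\,\p[\mathcal G^c]+t\le r^{3d}\big(r^{-7d}+t\big)+t\le1.\qedhere
\]
\end{proof}

\subsection{A weighted exploration}

The \emph{children} of a cell of level $j\ge1$ are the cells of level $j-1$ contained in it. The children of a cell of level $0$ are its vertices. We regard $K$ as a cell of level $J+1$. Two children of a cell are \emph{adjacent} if an open edge joins them. Fix an enumeration of the edges of $\Z^d$.

\paragraph{The exploration.} We define recursively how to explore a cell $D$ from one of its vertices $v$. Exploring a single vertex means adding it to a list. To explore $D$, first explore the child containing $v$, starting from $v$. Then, as long as some child is unexplored, select an open edge from an explored child to an unexplored child, and explore the latter from the endpoint of this edge. The edge is selected as follows.
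\begin{itemize}
\item If $D$ has level $0$ or $J+1$, take the first available edge in the enumeration.
\item If $D$ has level $1\le j\le J$, its slab consists of $b$ slabs of level $j-1$. Number them $1,\dots,b$, starting from the side on which $v$ lies, and define the \emph{index} of a child to be the number of its slab. Take an edge leading to a child of smallest possible index, breaking ties with the enumeration.
\end{itemize}
We explore $K$ from the origin. The second rule makes sense because $v$ always lies in one of the two extreme hyperplanes of the slab: either $v=0$, or $v$ is reached through an edge coming from outside the slab. We call the edge through which a cell is first reached its \emph{entrance edge}. For a child other than the first, the child from which this edge comes is its \emph{predecessor}.

This procedure lists the vertices of $K$ as $v_1=0,v_2,v_3,\dots$, and each cell occupies an interval of the list. At every time, the explored part of each cell is connected by open edges.

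\paragraph{The weights.} A child of a cell of level $1\le j\le J$ is \emph{late} if it is explored after a child of larger index. For $v\in K$, let $I_j(v)$ be the set of vertices of $D_j(v)$ listed no later than $v$. Let $L_j(v)$ be the set of those that belong to late children of $D_j(v)$. Define
\[
\kappa_j(v)=\begin{cases}
1-\frac1{4b}&\text{if }v\in L_j(v),\\[2pt]
1+\frac{\lambda^2}{4b}&\text{if }v\notin L_j(v)\text{ and }|L_j(v)|\ge\lambda^2|I_j(v)|,\\[2pt]
1&\text{otherwise,}
\end{cases}
\qquad\quad\kappa(v)=\prod_{j=1}^J\kappa_j(v).
\]
Both $v_t$ and $\kappa(v_t)$ are determined by the states of the edges touching $v_1,\dots,v_{t-1}$. The weights have average at most one, in the following deterministic sense.

\begin{lemma}\label{lem:weights}
For every cell $D\subset K$ of level $J$, we have $\sum_{v\in D}\kappa(v)\le|D|$.
\end{lemma}

\begin{proof}
We prove by induction on $j$ that
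\[
\sum_{v\in I}\kappa_1(v)\cdots\kappa_j(v)\le|I|
\]
for every initial segment $I$, in the order of exploration, of a cell of level $j$. This is trivial for $j=0$. Let $j\ge1$, and let $L$ be the set of vertices of $I$ in late children. Let $v^*$ be the last vertex of $I$ with $\kappa_j(v^*)>1$ and set $I^*=I_j(v^*)$, with $I^*=\emptyset$ if there is no such vertex. Then $|L|\ge\lambda^2|I^*|$, and on $I$ we have
\[
\kappa_j\le\1_{I\setminus L}+\Big(1-\frac1{4b}\Big)\1_L+\frac{\lambda^2}{4b}\1_{I^*}.
\]
Each of the sets $I\setminus L$, $L$ and $I^*$ is a disjoint union of initial segments of children. By the induction hypothesis, the sum is at most $|I|-\frac1{4b}|L|+\frac{\lambda^2}{4b}|I^*|\le|I|$.
\end{proof}

\paragraph{Cut vertices.} Set
\[
S=\{x:r\le x_1<2r\},\qquad Y=\{y:y_1\ge3r\},\qquad T=\sum_{x:\,x_1\ge r}\tau(x).
\]
For $y\in Y$, let $\Cut(y)$ be the set of vertices $v\in K\cap S$ that are joined to $y$ by an open path containing no vertex listed before $v$.

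\begin{lemma}\label{lem:upper}
We have
\[
\E\Big[\sum_{y\in Y}\ \sum_{v\in\Cut(y)}\kappa(v)\Big]\le T^2 .
\]
\end{lemma}

\begin{proof}
Condition on $v_1,\dots,v_{t-1}$ and on the edges touching them. This determines whether $v_t$ exists, as well as $v_t$ and $\kappa(v_t)$, and leaves the law of the other edges unchanged. If $v_t\in S$, the conditional expectation of the number of $y\in Y$ with $v_t\in\Cut(y)$ is at most $\sum_{y\in Y}\tau(y-v_t)\le T$. Summing over $t$ and using Lemma~\ref{lem:weights}, we bound the expectation by
\[
T\cdot\E\Big[\sum_{v\in K\cap S}\kappa(v)\Big]\le T\cdot\E|K\cap S|\le T^2.\qedhere
\]
\end{proof}

\subsection{Gates}

This section is deterministic. Fix a configuration and a vertex $y\in K\cap Y$. Consider a cell $D\subset K\cap S$ of level $0\le j\le J$. We call $D$ a \emph{gate} if there is an open path from $D$ to $y$ such that
\begin{itemize}
\item its first edge leaves the slab of $D$ on the side opposite to the entrance edge of $D$, and
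\item all its vertices, except the first one, are listed after $D$.
\end{itemize}
The first vertex of such a path belongs to $\Cut(y)$.

\begin{lemma}\label{lem:gates}
There exists a gate of level $J$. If $D$ is a gate of level $j\ge1$, then for every $i\in\{1,\dots,b\}$ some child of $D$ of index $i$ is a gate. Suppose moreover that exactly $b$ children of $D$ are gates, and denote by $B_i$ the one of index $i$. Then the following hold.
\begin{enumerate}
\item[(a)] No $B_i$ is late.
\item[(b)] For $i<b$, the cell $B_i$ is joined to $B_{i+1}$ by an open path in the union of their two slabs.
\item[(c)] Let $i<k<b$, and let $F$ be a child of index $i$. Suppose that $F$ is joined to $B_k$ by an open path that avoids $B_i$ and stays in the slabs numbered $i,\dots,k$. Then $F$ is late and is explored before $B_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow predecessors from the child of $K$ containing $y$ back to the child containing $0$. Read forwards, this gives a sequence of cells of level $J$, listed in increasing order, in which consecutive cells lie in neighbouring slabs. Consider the cell just before the first one lying in $\{2r\le x_1<3r\}$. It lies in $S$, it is entered from the left, and the rest of the sequence joins its right side to $y$. So it is a gate.

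Now let $D$ be a gate of level $j\ge1$, and let $\gamma$ be a path as in the definition. It starts in a child of index $b$. Following predecessors from this child, we obtain a sequence $F_1,\dots,F_n$ of children, listed in increasing order, where $F_1$ is the first child and $F_n$ contains the start of $\gamma$. Let $i_t$ be the index of $F_t$, and set $i_0=0$ and $i_{n+1}=b+1$. Then $|i_{t+1}-i_t|=1$ for all $t$.

If $i_{t-1}\ne i_{t+1}$, then $F_t$ is a gate, as one sees by going through $F_{t+1},\dots,F_n$ and then along $\gamma$. For each $i\in\{1,\dots,b\}$, this applies to the child just before the first visit of $(i_t)$ to $i+1$. Hence every index carries a gate.

Suppose from now on that there are no other gates among the children. Then $B_i$ is the child just described. The sequence $(i_t)$ never makes the two consecutive steps $i+1\to i\to i-1$, since this would produce a second gate of index $i$. Consequently it never visits $i-1$ after it has visited $i+1$. Between $B_i$ and $B_{i+1}$ it therefore takes only the values $i$ and $i+1$, which proves (b).

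Let $E_i$ be the set of children that can be reached from $F_1$ through adjacent children of index at most $i$. By the selection rule, all children in $E_i$ are explored before all other children, and the next child to be explored, if any, has index $i+1$. It follows that a child of index $i$ is late if and only if it is not in $E_i$. As $B_i\in E_i$, this proves (a).

In the setting of (c), we have $F\in E_k$ because $B_k\in E_k$. Hence $F$ is explored before $B_b$. Suppose that $F$ is not late, that is, $F\in E_i$. Walk through the children visited by the given path from $F$ to $B_k$, and then along the sequence $(F_t)$ from $B_k$ to $F_n$. The children in the second part are explored no earlier than $B_k$, so they are not in $E_i$. Let $F'$ be the last child of the walk that is in $E_i$. It belongs to the first part, so $F'\ne B_i$.

The next child of the walk is adjacent to $F'$ and is not in $E_i$. So it has index $i+1$, and $F'$ has index $i$. The child $F'$ is not entered from the slab numbered $i+1$, because it is not late. All subsequent children of the walk are explored after $F'$. Completing the walk with $\gamma$, we see that $F'$ is a second gate of index $i$. This is a contradiction, and (c) follows.
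\end{proof}

Counting gates gives $|\Cut(y)|\ge b^J=r$. On the event $\mathcal G$, the weights allow us to do better.

\begin{lemma}\label{lem:lower}
There exists $c_0=c_0(d)>0$ such that, on $\mathcal G$, for every $y\in K\cap Y$,
\[
\sum_{v\in\Cut(y)}\kappa(v)\ge r^{1+c_0}.
\]
\end{lemma}

\begin{proof}
We keep the configuration fixed and choose a random nested sequence of gates. We write $\mathbf E$ for the expectation over this choice. Let $G_J$ be a fixed gate of level $J$. Given $G_j$ with $j\ge1$, let $N_j\ge b$ be the number of its children that are gates, and choose $G_{j-1}$ uniformly among them. Finally, let $v$ be the first listed vertex of $G_0\cap\Cut(y)$, so that $G_j=D_j(v)$ for all $j$. Each gate of level $0$ that can be reached is chosen with probability $1/(N_1\cdots N_J)$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\sum_{w\in\Cut(y)}\kappa(w)\ge\mathbf E\Big[\prod_{j=1}^JN_j\kappa_j(v)\Big]\ge r\exp\Big(\sum_{j=1}^J\mathbf E\log\frac{N_j\kappa_j(v)}b\Big).
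\end{equation}

Say that level $j$ is \emph{plain} if $N_j=b$ and the late children of $G_j$ explored before $B_b$ contain fewer than $\lambda^2|G_j|$ vertices in total. Here $B_1,\dots,B_b$ are the gates of Lemma~\ref{lem:gates} for $D=G_j$. Whether level $j$ is plain depends only on $G_j$.

\paragraph{Levels that are not plain give a gain.} If $N_j>b$, then
\[
\frac{N_j\kappa_j(v)}b\ge\Big(1+\frac1b\Big)\Big(1-\frac1{4b}\Big)\ge1+\frac1{2b}.
\]
If $N_j=b$, then $\kappa_j(v)\ge1$ by Lemma~\ref{lem:gates}(a). If in addition level $j$ is not plain, then $\kappa_j(v)=1+\lambda^2/(4b)$ whenever $G_{j-1}=B_b$, which has conditional probability $1/b$. In all cases,
\begin{equation}\label{eq:gain}
\mathbf E\Big[\log\frac{N_j\kappa_j(v)}b\ \Big|\ G_j\Big]\ge c_1\1_{\{j\text{ is not plain}\}},\qquad c_1=\frac1b\log\Big(1+\frac{\lambda^2}{4b}\Big).
\end{equation}

\paragraph{Plain levels tend to be thin.} Let $X_j=\log(|G_j|/|G_{j-1}|)\ge0$. Say that level $j$ is \emph{balanced} if $\mathbf E[X_j\mid G_j]\le M$. On $\mathcal G$,
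\[
\sum_{j=1}^JX_j\le\log|K|\le3dJ\log b=\frac{JM}{10},
\]
so the expected number of levels that are not balanced is at most $J/10$. We claim that, if level $j$ is plain and balanced, then given $G_j$ the vertex $v$ is thin at level $j$ with probability at least $3/4$.

Set $x_i=\log(|G_j|/|B_i|)\ge0$. Since the level is balanced, $\sum_ix_i\le bM$. In particular, $|B_i|\ge\lambda|G_j|$ for every $i$. Write $G_{j-1}=B_h$, where $h$ is uniform on $\{1,\dots,b\}$. The threshold $V=\lambda|B_h|$ satisfies
\[
\lambda^2|G_j|\le V\le\lambda|G_j|.
\]
So every $B_i$ is heavy and, since the level is plain, no late child explored before $B_b$ is heavy.

It follows that, for $\ell<k<b$, the sequence $B_{k-1},\dots,B_{k-\ell}$ is a thread from $B_k$, in the direction of decreasing index. Indeed, (T1) is Lemma~\ref{lem:gates}(b). A path violating (T2) would stay in $G_j$, and by Lemma~\ref{lem:gates}(c) it would end in a heavy late child explored before $B_b$. This thread is narrow if $x_{k-1}\le\eps\ell$, because the component in the definition of narrowness is contained in $G_j$.

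Therefore $v$ is thin at level $j$ as soon as
\[
m\ell<h<b\qquad\text{and}\qquad x_{h-t\ell-1}\le\eps\ell\quad\text{for }t=0,\dots,m-1.
\]
At most $bM/(\eps\ell)$ indices $i$ have $x_i>\eps\ell$, and each of them excludes at most $m$ values of $h$. By \eqref{eq:constants}, the proportion of excluded values of $h$ is at most
\[
\frac{m\ell+1}b+\frac{mM}{\eps\ell}\le\frac1{10}+\frac1b+\frac1{10}\le\frac14 .
\]
This proves the claim.

\paragraph{Conclusion.} Let $Q$ be the expected number of levels that are not plain. On $\mathcal G$, the vertex $v$ is thin at fewer than $J/2$ levels. The claim therefore gives
\[
\frac J2\ge\frac34\Big(J-Q-\frac J{10}\Big),
\]
so that $Q\ge J/5$. By \eqref{eq:jensen} and \eqref{eq:gain}, the total weight of $\Cut(y)$ is at least $re^{c_1J/5}$. The lemma follows with $c_0=c_1/(5\log b)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:main}

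Since $\xi(p)\ge r$, summing \eqref{eq:plane} over $3r\le k<4r$ gives $\E|K\cap Y|\ge e^{-4}r$. Applying Lemmas~\ref{lem:upper}, \ref{lem:lower} and~\ref{lem:good} in this order, we obtain
\[
T^2\ge\E\Big[\1_{\mathcal G}\sum_{y\in K\cap Y}\ \sum_{v\in\Cut(y)}\kappa(v)\Big]\ge r^{1+c_0}\,\E\big[|K\cap Y|\1_{\mathcal G}\big]\ge r^{1+c_0}\big(e^{-4}r-1\big).
\]
Hence $T\gtrsim r^{1+c_0/2}$ for all large $J$, which is the statement of the lemma. \qed

\end{document}
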